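\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\RI}{\mathcal{R}_{\mathsf{I}}}
\newcommand{\RO}{\mathcal{R}_{\mathsf{O}}}
\newcommand{\RN}{\mathcal{R}_{\mathsf{N}}}
\newcommand{\jb}{{\bar{\jmath}}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}

\begin{document}

\title{Broadcast Channels with Leakage Constraints: A Larger Inner Bound and the Exact Worst-Case Loss of Marton Coding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A two-user broadcast channel (BC) carries a common message and two private messages, with a limit on the rate at which each private message leaks to the unintended receiver. A single-letter inner bound on the leakage-capacity region is derived that contains the Marton-type bound of Goldfeld, Kramer and Permuter. On some channels it is strictly larger for every pair of leakage thresholds. The gain comes from holding a correlated pair of auxiliary symbols fixed over several channel uses, so that their correlation is paid for only once. The worst-case loss of the Marton-type bound is then determined. On every BC that bound contains $3/4$ of the capacity region when leakage is unconstrained, and $1/2$ of it otherwise. Neither constant can be increased, even if the bound is applied to blocks of any fixed length. The extremal channels are built from a sparse random graph and linear hashing, and the new bound is within one bit per user of their capacity. In particular, Marton's region can miss a quarter of the sum capacity, and the Liu-Mari\'c-Spasojevi\'c-Yates region can miss half of the secrecy sum capacity. Finally, one finite BC is given on which no finite-letter extension of Marton's region is tight. All proofs are analytic.
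\end{abstract}

\begin{IEEEkeywords}
Broadcast channel, Marton's inner bound, multi-letter bounds, privacy leakage, secrecy.
\end{IEEEkeywords}

\section{Introduction}

Goldfeld, Kramer and Permuter \cite{GKP} placed broadcasting with and without secrecy in one model, in which private message $j$ may leak to the other receiver at rate $L_j$. Their main theorem is an inner bound based on Marton coding. It is optimal for semi-deterministic and physically degraded broadcast channels (BCs), and for degraded message sets. We enlarge this bound and determine how far below capacity it can lie.

\subsection{Past Work}

Without leakage constraints, the bound of \cite{GKP} is Marton's region \cite{Marton} in the form given by Gelfand and Pinsker \cite{GP}. With zero leakage and no common message, it is the region of Liu, Mari\'c, Spasojevi\'c and Yates (LMSY) \cite{LMSY}. A related rate-equivocation region appears in \cite{XCC}. Belzig \emph{et al.} \cite{BGSS} recently extended the LMSY region to quantum outputs and showed that its regularization is the capacity region. We know of no earlier channel on which the LMSY region itself was shown to be suboptimal.

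The optimality of Marton's region was open until Huang, Liu and Liu \cite{HLL} showed that its two-letter extension can be larger. Theirs is the closest earlier result. They found by numerical search a ternary channel with a certified two-letter gain of about $2.8\times10^{-6}$ nats at a fixed input distribution, and then removed the input constraint. This shows that the bound of \cite{GKP} is not tight when the leakage constraints are inactive. It leaves open whether the loss can be large, whether it persists under secrecy, and whether some finite-letter extension is always tight.

Several of our tools have a history. Short inner codes are known to improve on single-letter schemes in distributed source coding \cite{SP}. Graphs without small dense subgraphs were used by Muchnik \cite{Muchnik} and Chernov \emph{et al.} \cite{CMRSV} to construct pairs whose mutual information cannot be extracted; see \cite{MR} for a recent treatment. Our hashing estimates are variants of the leftover hash lemma \cite{ILL}. The universal guarantee below uses a form of randomized time division \cite{HP}. The last theorem adapts the formula of Gohari, Liu and Nair \cite{GLN} for Marton's region on sums of channels.

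\subsection{Model and Contributions}

We work in the model of \cite{GKP} and prove the following.
\begin{enumerate}
\item A single-letter inner bound that contains the one in \cite{GKP} (Theorem~\ref{TM:inner}).
\item A guarantee that the bound of \cite{GKP} contains a fixed fraction of the capacity region of every BC (Theorem~\ref{TM:guarantee}).
\item A family of BCs on which the new bound is nearly tight, while the old bound and its $k$-letter extension deliver asymptotically no more than this guarantee (Theorem~\ref{TM:extremal}). This gives the exact worst-case ratio for all $k$ and all $(L_1,L_2)$ (Corollary~\ref{COR:ratio}).
\item One BC on which the $k$-letter extension is suboptimal for every $k$, whenever $L_1=L_2$ (Theorem~\ref{TM:nofinite}).
\end{enumerate}
The only coding theorem and general converse that we import are those of \cite{GKP}, restated in Section~\ref{SUBSEC:known}.

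\subsection{Organization}

Section~\ref{SEC:notation} fixes notation, and Section~\ref{SEC:repetition} presents a Repetition Lemma. The problem and the results are stated in Section~\ref{SEC:results} and specialized in Section~\ref{SEC:special}. Section~\ref{SEC:example} constructs the extremal channels. Proofs are in Section~\ref{SEC:proofs} and the appendices, and Section~\ref{SEC:summary} concludes.

\section{Notations and Preliminary Definitions}\label{SEC:notation}

Alphabets are finite and logarithms are to base 2. The index $j$ ranges over $\{1,2\}$, and $\jb=3-j$. For a rate triple $R=(R_0,R_1,R_2)$ we write $R_\Sigma=R_0+R_1+R_2$. The $k$-fold product of a BC $W=W_{Y_1,Y_2|X}$ is $W^k$, and $\mathsf{D}(\cdot\|\cdot)$ is relative entropy. An event to the right of a conditioning bar means that the quantity is computed under the conditional law given that event.

A probability mass function (PMF) $Q$ of $(U_0,U_1,U_2,X)$ is always extended to $(Y_1,Y_2)$ through the channel. It defines the terms
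\begin{equation}\label{EQ:terms}
\begin{aligned}
\gamma_j&=I(U_0;Y_j), &\quad \alpha_j&=I(U_j;Y_j|U_0),\\
\iota&=I(U_1;U_2|U_0), &\quad \sigma_j&=\alpha_j-I(U_j;U_\jb,Y_\jb|U_0),
\end{aligned}
\end{equation}
and $\gamma=\min\{\gamma_1,\gamma_2\}$. The chain rule gives
\begin{equation}\label{EQ:identity}
\gamma_\jb+\alpha_1+\alpha_2-\iota=I(U_0,U_1,U_2;Y_\jb)+\sigma_j .
\end{equation}

\section{Repetition Lemma}\label{SEC:repetition}

\subsection{The Price of Correlation}

A Marton code draws the letters of its codewords independently, so it pays $\iota$ bits in every channel use to correlate them. If a part $(S_1,S_2)$ of $(U_1,U_2)$ is instead held fixed for $r$ uses, then $I(S_1;S_2)$ is paid once per $r$ uses. The drawback is that each receiver sees dependent outputs, which carry less information. The lemma below bounds both effects by single-letter quantities.

\subsection{Setup and Statement of the Lemma}

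\begin{definition}[Repetition Structure]\label{DEF:structure}
A repetition structure consists of:
\begin{enumerate}
\item A PMF $Q$ of $(U_0,U_1,U_2,X)$ and an integer $r\geq1$.
\item Functions $S_j$ of $U_j$ such that $S=(S_1,S_2)$ is independent of $U_0$.
\item Reference channels $\tilde Q_j(y|u_0)$ that are positive wherever $Q_{Y_j|U_0}(y|u_0)$ is.
\end{enumerate}
\end{definition}

Let $S'$ be an independent copy of $S$. Omitting summands with a zero numerator, define
\begin{align}
K_j(s,s')&=\sum_{u_0,y}Q(u_0)\,\frac{Q_{Y_j|U_0,S}(y|u_0,s)\,Q_{Y_j|U_0,S}(y|u_0,s')}{\tilde Q_j(y|u_0)},\label{EQ:kernel}\\
\delta_j&=\frac1r\log\Ex\big[K_j(S,S')^r\big],\qquad \beta=\Big(1-\frac1r\Big)I(S_1;S_2).\label{EQ:delta}
\end{align}
The \emph{repeated PMF} for $W^r$ draws $S$ once. It then draws $(U_{0,i},U_{1,i},U_{2,i},X_i)$, $i=1,\ldots,r$, independently from $Q$ conditioned on $S$. Its auxiliaries are $(U_0^r,U_1^r,U_2^r)$, and we mark its terms \eqref{EQ:terms} with a superscript $(r)$.

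\begin{lemma}[Repetition Lemma]\label{LEM:repetition}
Every repetition structure satisfies
\[
\gamma_j^{(r)}\geq r\gamma_j,\qquad \alpha_j^{(r)}\geq r(\alpha_j-\delta_j),\qquad \iota^{(r)}\leq r(\iota-\beta),\qquad \sigma_j^{(r)}\geq r(\sigma_j-\delta_j+\beta).
\]
\end{lemma}

The proof is in Section~\ref{PF:repetition}.

\section{Broadcast Channels with Privacy Leakage Constraints}\label{SEC:results}

\subsection{Problem Setting}

The messages $M_0,M_1,M_2$ are independent and uniform, with rates $R_0,R_1,R_2$. A stochastic encoder maps them to $X^n$, and receiver $j$ estimates $(M_0,M_j)$ from $Y_j^n$.

\begin{definition}[Leakage-Capacity Region \cite{GKP}]
Let $L_1,L_2\in[0,\infty]$. A triple $R\in\mathbb{R}_+^3$ is achievable if, for every $\zeta>0$, there are arbitrarily long codes with average error probability at most $\zeta$ and
\[
\tfrac1n I(M_j;Y_\jb^n)\leq L_j+\zeta,\qquad j=1,2.
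\]
The closure of the set of achievable triples is $\mathcal{C}(L_1,L_2)$.
\end{definition}

\subsection{Known Bounds}\label{SUBSEC:known}

Let $\RI(L_1,L_2)$ be the closure of the union, over all $Q$, of the triples $R\in\mathbb{R}^3_+$ such that, for $j=1,2$,
\begin{equation}\label{EQ:old}
R_0\leq\gamma,\qquad R_j\leq\sigma_j+L_j,\qquad R_0+R_j\leq\gamma+\alpha_j,\qquad R_\Sigma\leq\gamma+\alpha_1+\alpha_2-\iota .
\end{equation}
For a PMF of $(V_0,V_1,V_2,X)$ with $V_0-(V_1,V_2)-X$ Markov, put
\[
g=\min_j I(V_0;Y_j),\qquad a_j=I(V_j;Y_j|V_0),\qquad b_j=I(V_j;Y_j|V_0,V_\jb).
\]
Let $\RO(L_1,L_2)$ be the closure of the union, over these PMFs, of the triples $R\in\mathbb{R}^3_+$ such that, for $j=1,2$,
\begin{subequations}\label{EQ:outer}
\begin{gather}
R_0\leq g,\qquad R_0+R_j\leq g+a_j,\qquad R_\Sigma\leq g+a_j+b_\jb,\label{EQ:outer_a}\\
R_j\leq b_j-I(V_j;Y_\jb|V_0,V_\jb)+L_j,\qquad R_j\leq a_j-I(V_j;Y_\jb|V_0)+L_j.\label{EQ:outer_b}
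\end{gather}
\end{subequations}
Theorems 1 and 3 of \cite{GKP} state that
\begin{equation}\label{EQ:sandwich}
\RI(L_1,L_2)\subseteq\mathcal{C}(L_1,L_2)\subseteq\RO(L_1,L_2).
\end{equation}

The \emph{$k$-letter extension} $\RI^{(k)}(L_1,L_2)$ is $1/k$ times the region $\RI(kL_1,kL_2)$ of $W^k$. It is also an inner bound on $\mathcal{C}(L_1,L_2)$. It is convex, because a time-sharing variable can be placed in $U_0$. Product PMFs show that $\RI^{(k)}\subseteq\RI^{(kk')}$ for all $k,k'$.

\subsection{Leakage-Capacity Results}

\begin{theorem}[Inner Bound]\label{TM:inner}
Let $\RN(L_1,L_2)$ be the closed convex hull of the union, over all repetition structures, of the triples $R\in\mathbb{R}^3_+$ such that, for $j=1,2$,
\begin{subequations}\label{EQ:new}
\begin{align}
R_0&\leq\gamma\\
R_j&\leq\sigma_j-\delta_j+\beta+L_j\label{EQ:new_b}\\
R_0+R_j&\leq\gamma+\alpha_j-\delta_j\\
R_\Sigma&\leq\gamma+\alpha_1+\alpha_2-\iota-\delta_1-\delta_2+\beta .
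\end{align}
\end{subequations}
Then $\RI(L_1,L_2)\subseteq\RN(L_1,L_2)\subseteq\mathcal{C}(L_1,L_2)$. There is a BC for which the first inclusion is strict for every $(L_1,L_2)\in[0,\infty]^2$.
\end{theorem}

The proof is in Section~\ref{PF:inner}. Every term in \eqref{EQ:new} is computed from distributions on a single channel use, and $r$ enters only as a scalar parameter.

Two polytopes describe how large the improvement can be. For $c_1,c_2>0$ and $\xi\geq0$, let
\begin{align}
\mathcal{B}(c_1,c_2)&=\big\{R\in\mathbb{R}_+^3:\ R_0+R_j\leq c_j,\ j=1,2\big\},\\
\mathcal{P}_\xi(c_1,c_2;L_1,L_2)&=\bigg\{R\in\mathcal{B}(c_1,c_2):\ \sum_{j=1,2}\frac{\max\{R_j-L_j,\ R_\Sigma-c_\jb\}}{c_j}\leq1+\xi\bigg\}.\label{EQ:P}
\end{align}
The first is what two links of capacities $c_1$ and $c_2$ would allow if they did not interact. The next theorem limits what the bound \eqref{EQ:old} can lose.

\begin{theorem}[Universal Guarantee]\label{TM:guarantee}
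The following hold for every BC and all $L_1,L_2\in[0,\infty]$.
\begin{enumerate}
\item If $(c_0,c_1,c_2)\in\RO(L_1,L_2)$, then $(c_0,\frac12c_1,\frac12c_2)\in\RI(L_1,L_2)$.
\item If $(c_0,c_1,c_2)\in\RO(\infty,\infty)$, then $(c_0,\frac34c_1,\frac34c_2)\in\RI(\infty,\infty)$.
\item If $(0,c_1,c_2)\in\RO(0,0)$ and $c_1,c_2>0$, then $\mathcal{P}_0(c_1,c_2;L_1,L_2)\subseteq\RI(L_1,L_2)$.
\end{enumerate}
\end{theorem}

The proof is in Section~\ref{PF:guarantee}. On the channels of the next theorem, the guarantee in part 3) is essentially all that \eqref{EQ:old} achieves.

\begin{theorem}[Extremal Channels]\label{TM:extremal}
Let $h_1,h_2,r\geq4$ be integers and $\epsilon\in(0,1]$. Put
\[
h=\max\{h_1,h_2\},\qquad d=rh,\qquad c_j=\epsilon h_j,\qquad \eta=\frac{2h+5}{r},\qquad \Delta=\log d+9,
\]
and assume that $\eta<\min\{c_1,c_2\}$. There is a BC with $|\mathcal{X}|\leq2^{2d}$ such that, for all $L_1,L_2\in[0,\infty]$ and all $k\geq1$,
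\begin{gather}
\mathcal{B}(c_1-\eta,c_2-\eta)\subseteq\RN(L_1,L_2)\subseteq\mathcal{C}(L_1,L_2)\subseteq\mathcal{B}(c_1,c_2),\label{EQ:ext_new}\\
\mathcal{P}_0(c_1-\eta,c_2-\eta;L_1,L_2)\subseteq\RI^{(k)}(L_1,L_2)\subseteq\mathcal{P}_\xi(c_1,c_2;L_1,L_2),\label{EQ:ext_old}
\end{gather}
where $\xi=\Delta/h_1+\Delta/h_2+(k-1)\epsilon$.
\end{theorem}

The channel is described in Section~\ref{SEC:example} and analyzed in Sections~\ref{PF:oneletter} and~\ref{PF:extremal}.

\begin{corollary}[Exact Worst-Case Ratio]\label{COR:ratio}
Fix $k\geq1$ and $L_1,L_2\in[0,\infty]$. The largest $\rho$ such that $\rho\,\mathcal{C}(L_1,L_2)\subseteq\RI^{(k)}(L_1,L_2)$ for every BC is
\[
\rho=\begin{cases}3/4,& L_1=L_2=\infty,\\ 1/2,&\text{otherwise.}\end{cases}
\]
The answer is the same with $\RN$ or $\RO$ in place of $\mathcal{C}$.
\end{corollary}

See Section~\ref{PF:ratio} for the proof. Thus the factor by which $\RN$ improves on $\RI$ in the worst case is the largest that any inner bound could attain. The channels in Corollary~\ref{COR:ratio} depend on $k$. For equal thresholds, one channel defeats all $k$.

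\begin{theorem}[No Finite-Letter Extension is Tight]\label{TM:nofinite}
There is a BC with finite alphabets such that, for every $k\geq1$ and every $L\in[0,\infty]$, the largest value of $R_\Sigma$ in $\RI^{(k)}(L,L)$ is strictly smaller than the largest value in $\mathcal{C}(L,L)$.
\end{theorem}

The proof is in Section~\ref{PF:nofinite}.

\section{Special Cases}\label{SEC:special}

In this section we apply Theorem~\ref{TM:extremal} with $k=1$, $\epsilon=1$ and $h_1=h_2=h$. Unless stated otherwise $r=2h+5$, so that $\eta=1$ and $\Delta=O(\log h)$. The point $(0,h-1,h-1)$ then lies in $\RN(0,0)$, that is, it is achievable with both messages secret.

\subsection{Marton's Inner Bound}

By \eqref{EQ:ext_old}, every point of $\RI(\infty,\infty)$ satisfies
\begin{equation}\label{EQ:marton}
R_\Sigma\leq\tfrac32h+\Delta ,
\end{equation}
while the sum capacity is at least $2h-2$. The ratio tends to $3/4$ as $h\to\infty$.

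Taking $r=16$ instead leaves a gap of at least $h/4-\log h-14$ bits, with $\log|\mathcal{X}|\leq32h$. The additive loss of Marton's region can therefore be linear in $\log|\mathcal{X}|$, which is the largest possible order.

\subsection{Two Confidential Messages}

Every point of $\RI(L_1,L_2)$ also satisfies
\begin{equation}\label{EQ:lmsy}
R_1+R_2\leq h+L_1+L_2+2\Delta .
\end{equation}
For $L_1=L_2=0$, the LMSY region is thus within $O(\log h)$ bits of time division. The secrecy-capacity region, by contrast, is within one bit per user of the square $[0,h]^2$.

\subsection{One Confidential Message}

For $L_1=0$, $L_2=\infty$ and $R_0=0$, \eqref{EQ:ext_old} gives $2R_1+R_2\leq2h+2\Delta$. The symmetric rate in $\RI$ is then asymptotically $2/3$ of the optimum. The worst-case ratio $1/2$ is approached with $h_1\ll h_2$.

\section{Example}\label{SEC:example}

We now construct the channel of Theorem~\ref{TM:extremal}. Let $m=2h$ and $D=6d$, and note that $d\geq16$ and $m\leq d/2$. The input alphabet is a graph in which each vertex has many neighbors but all small subgraphs are sparse.

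\begin{lemma}[Locally Sparse Graph]\label{LEM:graph}
There is a symmetric set $G\subseteq\mathbb{F}_2^d\times\mathbb{F}_2^d$ with the following properties.
\begin{enumerate}
\item Every $a\in\mathbb{F}_2^d$ has between $\frac12 2^{d-m}$ and $\frac32 2^{d-m}$ neighbors.
\item If $B_1,B_2\subseteq\mathbb{F}_2^d$ and $\min\{|B_1|,|B_2|\}\leq2^m$, then $|G\cap(B_1\times B_2)|\leq D\max\{|B_1|,|B_2|\}$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{APP:graph}. The channel input is a pair $X=(A_1,A_2)\in G$. In each use the channel draws independent uniform matrices $\Gamma_j\in\mathbb{F}_2^{h_j\times d}$. With probability $\epsilon$ it outputs
\begin{equation}\label{EQ:channel}
Y_j=(\Gamma_j,\Gamma_jA_j),\qquad j=1,2,
\end{equation}
and otherwise both outputs are erased. The matrices and the erasure are independent of each other and of the input. Since $\Gamma_j$ is independent of $X$, we have $I(X;Y_j)\leq c_j$.

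To see the mechanism, let $\epsilon=1$ and $h_1=h_2=h$. Suppose the encoder sends a uniform element of $G$ and holds it for $r$ uses. Each receiver collects $rh=d$ random parities and essentially learns its vertex. The correlation between the two vertices costs about $2h$ bits in total, which is negligible per use.

A one-letter scheme gets only $h$ parities of each vertex. It must therefore either pay the full price of about $2h$ bits in every use, or work inside small vertex sets. In small sets the graph is so sparse that one endpoint of an edge nearly determines the other, and then only one user can have secrecy. The next lemma makes this precise.

\begin{lemma}[One-Letter Converse]\label{LEM:oneletter}
Let $\epsilon=1$. For every PMF $Q$ there are $\theta_1,\theta_2\geq0$ with $\theta_1+\theta_2=1$ such that
\[
\sigma_j\leq\theta_jh_j+\Delta,\qquad j=1,2.
\]
\end{lemma}

Table~\ref{TAB:numbers} evaluates \eqref{EQ:ext_new}, \eqref{EQ:marton} and \eqref{EQ:lmsy} for two members of the family.

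\begin{table}[ht]
\centering
\caption{Largest $R_1+R_2$, in bits per use, for $\epsilon=1$, $h_1=h_2=h$ and $r=2h+5$}\label{TAB:numbers}
\begin{tabular}{ccccc}
\hline
$h$ & LMSY region & Marton's region & $\RN(0,0)$ & $\mathcal{C}(\infty,\infty)$\\
\hline
$64$ & $\leq108.2$ & $\leq118.1$ & $\geq126$ & $\leq128$\\
$1024$ & $\leq1084.1$ & $\leq1566.1$ & $\geq2046$ & $\leq2048$\\
\hline
\end{tabular}
\end{table}

\section{Proofs}\label{SEC:proofs}

\subsection{Proof of Lemma \ref{LEM:repetition}}\label{PF:repetition}

Under the repeated PMF each letter has law $Q$. Because $U_0$ is independent of $S$, the sequence $U_0^r$ is i.i.d.\ and independent of $S$. Hence
\[
I(U_0^r;Y_j^r)\geq\sum_{i=1}^rI(U_{0,i};Y_{j,i})=r\gamma_j .
\]

Let $P$ be the conditional PMF of $Y_j^r$ given $U_0^r$, so that $P(y^r|u_0^r)=\sum_sQ(s)\prod_iQ_{Y_j|U_0,S}(y_i|u_{0,i},s)$. Then
\begin{align}
rH(Y_j|U_0)-H(Y_j^r|U_0^r)
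&\stackrel{(a)}\leq\Ex\log\frac{P(Y_j^r|U_0^r)}{\prod_i\tilde Q_j(Y_{j,i}|U_{0,i})}\nonumber\\
&\stackrel{(b)}\leq\log\sum_{u_0^r,y^r}\Big(\prod_iQ(u_{0,i})\Big)\frac{P(y^r|u_0^r)^2}{\prod_i\tilde Q_j(y_i|u_{0,i})}\nonumber\\
&\stackrel{(c)}=r\delta_j,\label{EQ:jensen}
\end{align}
where:\\
(a) holds because $H(Y_j|U_0)\leq-\Ex\log\tilde Q_j(Y_j|U_0)$;\\
(b) is Jensen's inequality;\\
(c) follows by expanding the square as a sum over $(s,s')$ and factoring over $i$.\\
Together with $H(Y_j^r|U_0^r,U_j^r)\leq rH(Y_j|U_0,U_j)$, this gives $\alpha_j^{(r)}\geq r(\alpha_j-\delta_j)$.

Next, let $Z$ be either $U_\jb$ or $(U_\jb,Y_\jb)$. In both cases $Z$ determines $S_\jb$. We have
\begin{align*}
H(U_j^r|U_0^r)&\leq H(S_j)+rH(U_j|U_0,S_j),\\
H(Z^r|U_0^r)&\leq H(S_\jb)+rH(Z|U_0,S_\jb),\\
H(U_j^r,Z^r|U_0^r)&=H(S)+rH(U_j,Z|U_0,S),
\end{align*}
where the last line uses the conditional independence of the letters given $S$. For $r=1$ all three relations are equalities. Therefore
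\[
I(U_j^r;Z^r|U_0^r)\leq I(S_1;S_2)+r\big[I(U_j;Z|U_0)-I(S_1;S_2)\big]=r\big[I(U_j;Z|U_0)-\beta\big].
\]
The two choices of $Z$ yield the bounds on $\iota^{(r)}$ and $\sigma_j^{(r)}$.\hfill$\blacksquare$

\subsection{Proof of Theorem \ref{TM:inner}}\label{PF:inner}

Take $r=1$, constant $S$ and $\tilde Q_j=Q_{Y_j|U_0}$. Then $\delta_j=\beta=0$ and \eqref{EQ:new} becomes \eqref{EQ:old}, so $\RI\subseteq\RN$.

If $R$ satisfies \eqref{EQ:new}, then by Lemma~\ref{LEM:repetition} the triple $rR$ satisfies \eqref{EQ:old} for $W^r$, with the repeated PMF and thresholds $rL_j$. Hence $R\in\RI^{(r)}(L_1,L_2)$. A convex combination of finitely many such points lies in $\RI^{(k)}(L_1,L_2)$, where $k$ is a common multiple of their values of $r$. It is thus in the closed set $\mathcal{C}(L_1,L_2)$, which proves $\RN\subseteq\mathcal{C}$.

Strictness follows from Theorem~\ref{TM:extremal}, whose proof uses only the two inclusions just shown. For the channel with $h=64$ in Table~\ref{TAB:numbers}, the point $(0,63,63)$ lies in $\RN(0,0)$ but not in $\RI(\infty,\infty)$. Both regions grow with the thresholds, so the inclusion is strict for all $(L_1,L_2)$.\hfill$\blacksquare$

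\subsection{Proof of Theorem \ref{TM:guarantee}}\label{PF:guarantee}

We use two properties that are evident from \eqref{EQ:old}. First, $\RI$ is closed under decreasing a rate. Second, common rate can be transferred: if $R\in\RI(L_1,L_2)$, $t_1,t_2\geq0$ and $t_1+t_2\leq R_0$, then
\begin{equation}\label{EQ:transfer}
(R_0-t_1-t_2,\ R_1+t_1,\ R_2+t_2)\in\RI(L_1+t_1,L_2+t_2).
\end{equation}

\textbf{A basic point:} Let $(c_0,c_1,c_2)\in\RO(\ell_1,\ell_2)$, and let $\theta_1,\theta_2\geq0$ with $\theta_1+\theta_2\leq1$. With the convention $0\cdot\infty=0$, we claim that
\begin{equation}\label{EQ:basic}
R\triangleq\Big(c_0+\min_j(1-\theta_j)c_j,\ \theta_1c_1,\ \theta_2c_2\Big)\in\RI(\theta_1\ell_1,\theta_2\ell_2).
\end{equation}
Since $\RI$ is closed, we may assume that $(c_0,c_1,c_2)$ satisfies \eqref{EQ:outer} with thresholds $\ell_j$ for some $(V_0,V_1,V_2,X)$. Let $J\in\{0,1,2\}$ be independent of these variables, with $\Prob(J=j)=\theta_j$ for $j=1,2$. When $J=0$, set $U_0=(J,V_0,V_1,V_2)$. When $J=j$, set $U_0=(J,V_0,V_\jb)$ and $U_j=V_j$. All unspecified auxiliaries are constant.

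This choice gives $\iota=0$ and $\alpha_j=\theta_jb_j$. By \eqref{EQ:outer_b},
\[
\sigma_j=\theta_j\big[b_j-I(V_j;Y_\jb|V_0,V_\jb)\big]\geq\theta_j(c_j-\ell_j),
\]
which is the leakage inequality in \eqref{EQ:old}. The variable $U_0$ always contains $V_0$, and it contains $V_j$ unless $J=j$. The pair $(U_0,U_j)$ always contains $(V_0,V_j)$. Hence
\begin{equation}\label{EQ:gammas}
\gamma_j\geq g+(1-\theta_j)a_j,\qquad \gamma_j+\alpha_j\geq g+a_j .
\end{equation}
For $0\leq y\leq x\leq1$, combining the three inequalities of \eqref{EQ:outer_a} with weights $1-x$, $x-y$ and $y$ gives
\[
c_0+xc_j+yc_\jb\leq g+xa_j+yb_\jb .
\]
Take $(x,y)$ equal to $(1-\theta_j,0)$, $(1-\theta_j,\theta_\jb)$, $(1,0)$ and $(1,\theta_\jb)$. With \eqref{EQ:gammas}, these choices give, respectively,
\[
R_0\leq\gamma_j,\qquad R_0+R_\jb\leq\gamma_j+\alpha_\jb,\qquad R_0+R_j\leq\gamma_j+\alpha_j,\qquad R_\Sigma\leq\gamma_j+\alpha_1+\alpha_2 .
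\]
As this holds for both $j$, \eqref{EQ:basic} follows.

\textbf{Part 1:} Take $\theta_1=\theta_2=1/2$ in \eqref{EQ:basic} and decrease the common rate to $c_0$.

\textbf{Part 2:} By part 1 we may assume $c=c_1+c_2>0$. Take $\theta_j=c_j/c$, so that the common rate in \eqref{EQ:basic} is $c_0+\theta_1\theta_2c$. Let $\rho=1-\theta_1\theta_2$ and $t_j=(\rho-\theta_j)c_j$. Then $t_j\geq0$ and
\[
t_1+t_2=c\,(1-\theta_1\theta_2-\theta_1^2-\theta_2^2)=\theta_1\theta_2c .
\]
By \eqref{EQ:transfer}, $(c_0,\rho c_1,\rho c_2)\in\RI(\infty,\infty)$, and $\rho\geq3/4$.

\textbf{Part 3:} Let $R\in\mathcal{P}_0(c_1,c_2;L_1,L_2)$ and put $p_j=\max\{0,R_j-L_j,R_\Sigma-c_\jb\}$. Since $R\in\mathcal{B}(c_1,c_2)$, we have $p_j\leq R_j\leq c_j$. It follows that $p_1/c_1+p_2/c_2\leq1$: this is immediate if some $p_j$ is zero, and it is \eqref{EQ:P} otherwise. Now \eqref{EQ:basic} with $\theta_j=p_j/c_j$ shows that
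\[
\big(\min_j(c_j-p_j),\ p_1,\ p_2\big)\in\RI(0,0).
\]
Apply \eqref{EQ:transfer} with $t_j=R_j-p_j\in[0,L_j]$. The remaining common rate is $\min_j(c_j+p_\jb)-R_1-R_2\geq R_0$, so $R\in\RI(L_1,L_2)$.\hfill$\blacksquare$

\subsection{Proof of Lemma \ref{LEM:oneletter}}\label{PF:oneletter}

The terms $\sigma_j$ are averages over the values of $U_0$, and the claim is preserved by averaging. We may therefore take $U_0$ constant. For each value $u$ of $U_j$ define the list
\[
\mathcal{L}_j(u)=\big\{a:\ \Prob(A_j=a|U_j=u)\geq2^{-h_j}\big\},
\]
which has at most $2^{h_j}$ elements. We need two lemmas, proved in Appendices~\ref{APP:hash} and~\ref{APP:split}. In both, $E$ is an event of positive probability determined by $(U_1,U_2,X)$.

\begin{lemma}[Hashing]\label{LEM:hash}
If $A_j\in\mathcal{L}_j(U_j)$ on $E$, then $H(A_j|U_j,Y_j,E)\leq1$. If $A_j\notin\mathcal{L}_j(U_j)$ on $E$, then $\Prob(E)\,I(U_j;Y_j|E)\leq1$.
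\end{lemma}

\begin{lemma}[Splitting the Graph]\label{LEM:split}
For every PMF of $X$ there is a partition $G=G_0\cup G_1\cup G_2$ with the following properties.
\begin{enumerate}
\item For $j=1,2$, each vector is the $j$-th coordinate of at most $2D$ pairs in $G_j$.
\item If $X\in G_0$ on $E$, then $I(A_1;A_2|E)\geq m-\log D+2\log\Prob(E)$.
\end{enumerate}
\end{lemma}

Define a function $J$ of $(U_1,U_2,X)$ as follows. Set $J=1$ if $A_1\notin\mathcal{L}_1(U_1)$. Set $J=2$ if $A_1\in\mathcal{L}_1(U_1)$ and $A_2\notin\mathcal{L}_2(U_2)$. If both vertices are in their lists, set $J=3$, $4$ or $5$ according as $X$ is in $G_2$, $G_1$ or $G_0$.

Let $q_t=\Prob(J=t)$, and let $\sigma_j(t)$ be $\sigma_j$ computed given $J=t$. Values of $t$ with $q_t=0$ are ignored. Since
\begin{align*}
I(U_j;Y_j)&\leq I(U_j;J)+I(U_j;Y_j|J),\\
I(U_j;U_\jb,Y_\jb)&\geq I(U_j;J)+I(U_j;U_\jb,Y_\jb|J)-H(J),
\end{align*}
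we have
\begin{equation}\label{EQ:types}
\sigma_j\leq\log5+\sum_tq_t\sigma_j(t).
\end{equation}
The matrices are independent of $(U_1,U_2,X)$, so conditioning on $J$ does not change the channel. In particular, $\sigma_j(t)\leq I(U_j;Y_j|J=t)\leq h_j$ for every $t$. We now show that in each case one of the users has almost no secrecy rate.

\textbf{Cases 1 and 2:} Lemma~\ref{LEM:hash} gives $q_1\sigma_1(1)\leq1$ and $q_2\sigma_2(2)\leq1$.

\textbf{Cases 3 and 4:} Let $E=\{J=3\}$. Then
\begin{align*}
\sigma_1(3)&\stackrel{(a)}\leq I(U_1;A_1|E)-I(U_1;U_2,Y_2|E)\\
&\leq H(A_1|U_2,Y_2,E)\\
&\leq H(A_2|U_2,Y_2,E)+H(A_1|A_2,E)\\
&\stackrel{(b)}\leq1+\log(2D),
\end{align*}
where (a) is data processing and (b) uses Lemmas~\ref{LEM:hash} and~\ref{LEM:split}. In the same way, $\sigma_2(4)\leq1+\log(2D)$.

\textbf{Case 5:} Let $E=\{J=5\}$. Then
\begin{align*}
I(U_1;U_2,Y_2|E)&\geq I(U_1;A_2|E)-H(A_2|U_2,Y_2,E)\\
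&\geq I(A_1;A_2|E)-H(A_1|U_1,E)-H(A_2|U_2,Y_2,E)\\
&\stackrel{(a)}\geq m-\log D+2\log q_5-h_1-1,
\end{align*}
where (a) uses both lemmas and $|\mathcal{L}_1(u)|\leq2^{h_1}$. As $m\geq2h_1$ and $-2q\log q<1.07$ on $(0,1]$, we obtain
\[
q_5\sigma_1(5)\leq q_5(1+\log D)+1.07 .
\]

Put $\theta_1=q_2+q_4$ and $\theta_2=q_1+q_3+q_5$. Inserting the above bounds into \eqref{EQ:types} gives, for both $j$,
\[
\sigma_j\leq\theta_jh_j+\log5+1+\big(1+\log(12d)\big)+1.07\leq\theta_jh_j+\log d+9 .
\]
\hfill$\blacksquare$

\subsection{Proof of Theorem \ref{TM:extremal}}\label{PF:extremal}

\textbf{Achievability:} Let $X$ be uniform on $G$. Part 1 of Lemma~\ref{LEM:graph} gives $\Prob(A_j=a)\leq3\cdot2^{-d}$ and $|G|\geq2^{2d-m-1}$. Hence $I(A_1;A_2)\leq2d-\log|G|\leq2h+1$.

Choose $U_0$ constant and $U_j=S_j=A_j$. Let $\tilde Q_j$ give mass $1-\epsilon$ to the erasure and spread the rest uniformly over $\mathbb{F}_2^{h_j\times d}\times\mathbb{F}_2^{h_j}$. For $s=(a_1,a_2)$ and $s'=(a_1',a_2')$,
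\[
K_j(s,s')=1-\epsilon+\epsilon\,2^{h_j}\,\Prob(\Gamma_ja_j=\Gamma_ja_j').
\]
This equals $1$ if $a_j\neq a_j'$, and is at most $2^{h}$ otherwise. Therefore
\[
\Ex\big[K_j(S,S')^r\big]\leq1+2^{rh}\cdot3\cdot2^{-d}=4,\qquad\text{so}\qquad\delta_j\leq2/r .
\]
Two applications of Jensen's inequality give $\mathsf{D}(Q_{Y_j}\|\tilde Q_j)\leq\log\Ex K_j(S,S')\leq\delta_j$. Thus
\[
\alpha_j=c_j-\mathsf{D}(Q_{Y_j}\|\tilde Q_j)\geq c_j-2/r .
\]
Since $A_j-A_\jb-Y_\jb$ is Markov, $\sigma_j=\alpha_j-\iota$, where $\iota=I(A_1;A_2)$. Consequently
\begin{equation}\label{EQ:rate}
\sigma_j-\delta_j+\beta=\alpha_j-\delta_j-\frac{\iota}{r}\geq c_j-\frac{2h+5}{r}=c_j-\eta .
\end{equation}
Write $c_j'=c_j-\eta$. With $R_0=0$ and $L_1=L_2=0$, the two inequalities \eqref{EQ:new_b} imply the rest of \eqref{EQ:new}. Hence $(0,c_1',c_2')\in\RN(0,0)\subseteq\RO(0,0)$. Part 3 of Theorem~\ref{TM:guarantee} and $\RI\subseteq\RI^{(k)}$ now give the first inclusion in \eqref{EQ:ext_old}.

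Suppose without loss of generality that $c_1'\leq c_2'$. The point $(c_1',0,c_2'-c_1')$ belongs to $\mathcal{P}_0(c_1',c_2';0,0)$, and hence to $\RN(0,0)$. Every point of $\mathcal{B}(c_1',c_2')$ is dominated by a convex combination of this point and $(0,c_1',c_2')$. This proves the first inclusion in \eqref{EQ:ext_new}. The last one is the point-to-point converse, since $I(X;Y_j)\leq c_j$.

\textbf{Converse for $\RI^{(k)}$:} Fix a PMF for $W^k$, and let $\sigma_1,\sigma_2$ be its terms. The set $\mathcal{N}$ of unerased positions is independent of the auxiliaries and the inputs, and both receivers see it. So $\sigma_j$ is the average of its values $\sigma_j(\mathcal{N})$ given $\mathcal{N}$.

We always have $\sigma_j(\mathcal{N})\leq|\mathcal{N}|h_j$. When $|\mathcal{N}|=1$, Lemma~\ref{LEM:oneletter} applies to the one surviving letter. Let
\[
p=\Prob(|\mathcal{N}|=1)=k\epsilon(1-\epsilon)^{k-1},
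\]
so that $p\leq k\epsilon$ and $k\epsilon-p\leq k\epsilon(k-1)\epsilon$. Since $\Ex|\mathcal{N}|=k\epsilon$,
\begin{equation}\label{EQ:kletter}
\frac{\sigma_1}{h_1}+\frac{\sigma_2}{h_2}\leq p\Big(1+\frac{\Delta}{h_1}+\frac{\Delta}{h_2}\Big)+2(k\epsilon-p)\leq k\epsilon(1+\xi).
\end{equation}

Now let $kR$ satisfy \eqref{EQ:old} for this PMF, with thresholds $kL_j$. Then $k(R_0+R_j)\leq\gamma_j+\alpha_j\leq kc_j$ and $k(R_j-L_j)\leq\sigma_j$. By \eqref{EQ:identity}, we also have $kR_\Sigma\leq kc_\jb+\sigma_j$. Thus
\[
\max\{R_j-L_j,\ R_\Sigma-c_\jb\}\leq\sigma_j/k .
\]
Dividing by $c_j=\epsilon h_j$, summing over $j$ and using \eqref{EQ:kletter} gives $R\in\mathcal{P}_\xi(c_1,c_2;L_1,L_2)$. This set is closed, so it contains $\RI^{(k)}(L_1,L_2)$.\hfill$\blacksquare$

\subsection{Proof of Corollary \ref{COR:ratio}}\label{PF:ratio}

By Theorem~\ref{TM:guarantee}, the stated values of $\rho$ work for $\RO$, and hence for $\mathcal{C}$ and $\RN$. It remains to show that no larger value works for $\RN$.

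Apply Theorem~\ref{TM:extremal} with $\epsilon=1/n$, $h_1=n^2$, $h_2\in\{n^2,n^3\}$ and $r=2h+5$. Then $\eta=1$, $c_1=n$ and $c_2\in\{n,n^2\}$, and $\xi\to0$ as $n\to\infty$. If $\rho\RN\subseteq\RI^{(k)}$, then
\[
\rho\,(0,c_1-1,c_2-1)\in\mathcal{P}_\xi(c_1,c_2;L_1,L_2).
\]
For $c_2=n$, use $R_\Sigma-c_\jb$ in both summands of \eqref{EQ:P}. The limit is $2(2\rho-1)\leq1$, so $\rho\leq3/4$.

If $L_1<\infty$, take $c_2=n^2$. Use $R_1-L_1$ in the first summand and $R_\Sigma-c_1$ in the second. Each tends to $\rho$, so $\rho\leq1/2$. The case $L_2<\infty$ is symmetric.\hfill$\blacksquare$

\subsection{Proof of Theorem \ref{TM:nofinite}}\label{PF:nofinite}

Let $W$ be the channel of Section~\ref{SEC:example} with $\epsilon=1$, $h_1=h_2=h=64$ and $r=133$. Form $\widehat W$ by adding one \emph{idle} input, which produces a new output symbol at both receivers. Since $G$ is symmetric, a permutation of the inputs exchanges the two receivers. This holds for $W$, for $\widehat W$ and for their powers, and we call such channels symmetric.

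\textbf{A formula for the sum rate:} For a PMF $Q$ and $\nu\in[0,1]$, let
\[
F_0=\tfrac12(\gamma_1+\gamma_2)+\alpha_1+\alpha_2-\iota,\qquad F_1=\tfrac12(\gamma_1+\gamma_2)+\sigma_1+\sigma_2,\qquad F_\nu=(1-\nu)F_0+\nu F_1 .
\]
Note that $F_1\leq F_0$. On a symmetric channel, the largest $R_\Sigma$ in $\RI(L,L)$ equals
\begin{equation}\label{EQ:minimax}
\sup_Q\min\{F_0,F_1+2L\}=\min_{\nu\in[0,1]}\Big[\sup_QF_\nu+2\nu L\Big].
\end{equation}
For $L=\infty$ the minimum is read as the value at $\nu=0$.

Indeed, \eqref{EQ:old} implies $R_\Sigma\leq\min\{F_0,F_1+2L\}$. Conversely, mix $Q$ with its mirror image through a fair coin placed in $U_0$, and take
\[
R_0=\tfrac12(\gamma_1+\gamma_2),\qquad R_1=R_2=\tfrac12\min\{\alpha_1+\alpha_2-\iota,\ \sigma_1+\sigma_2+2L\}.
\]
These rates satisfy \eqref{EQ:old} for the mixture. If the last minimum is negative, make $U_1,U_2$ constant and take $R_1=R_2=0$ instead. The equality in \eqref{EQ:minimax} is the separation theorem in the plane. It applies because time sharing makes the set of pairs dominated by some $(F_0,F_1)$ convex.

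\textbf{The channel $W$:} Let $\Phi_n(\nu)=\sup_QF_\nu$ for $W^n$, with $\Phi_0=0$. Then $0\leq\Phi_n\leq2hn$, and product PMFs show that $\Phi_{n+n'}\geq\Phi_n+\Phi_{n'}$. For one letter, \eqref{EQ:identity} and Lemma~\ref{LEM:oneletter} give
\[
F_0\leq h+\tfrac12(\sigma_1+\sigma_2)\leq\tfrac32h+\Delta<119 .
\]
For $r$ letters, Lemma~\ref{LEM:repetition} and \eqref{EQ:rate} give a PMF with $F_1\geq126r$. Hence, for every $\nu$,
\begin{equation}\label{EQ:gain}
2^{\Phi_r(\nu)}\geq2^{r\Phi_1(\nu)}+1 .
\end{equation}

\textbf{The channel $\widehat W$:} Let $\Psi_k(\nu)=\sup_QF_\nu$ for $\widehat W^k$. Let $T\in\{0,1\}^k$ mark the positions that are not idle, and write $|t|$ for Hamming weight. The vector $T$ is a function of the input and of either output. The chain rule therefore gives
\[
F_0=I(U_0,U_1,U_2;T)+\sum_t\Prob(T=t)F_0(t),\qquad F_1=I(U_0;T)+\sum_t\Prob(T=t)F_1(t),
\]
where $F_i(t)$ is computed given $T=t$. Given $T=t$, the channel acts as $W^{|t|}$. It follows that
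\[
F_\nu\leq H(T)+\Ex\,\Phi_{|T|}(\nu).
\]
This bound is approached by including $T$ in $U_0$ and choosing nearly optimal conditional PMFs. Maximizing over the law of $T$ yields, as in \cite{GLN},
\begin{equation}\label{EQ:sumchannel}
2^{\Psi_k(\nu)}=\sum_{t\in\{0,1\}^k}2^{\Phi_{|t|}(\nu)} .
\end{equation}

Write each $t\in\{0,1\}^{rk}$ as $r$ blocks $t_1,\ldots,t_r$ of length $k$. By superadditivity, $2^{\Phi_{|t|}}\geq\prod_i2^{\Phi_{|t_i|}}$. When every block has weight one, \eqref{EQ:gain} improves this by at least $1$. Summing over $t$,
\[
2^{\Psi_{rk}(\nu)}\geq2^{r\Psi_k(\nu)}+1 .
\]
By \eqref{EQ:sumchannel}, $\Psi_k\leq k(1+2h)$. So there is a $\kappa_k>0$, independent of $\nu$, with
\[
\frac{\Psi_{rk}(\nu)}{rk}\geq\frac{\Psi_k(\nu)}{k}+\kappa_k .
\]
By \eqref{EQ:minimax}, the largest sum rate in $\RI^{(k)}(L,L)$ is $\min_\nu[\Psi_k(\nu)/k+2\nu L]$. The largest sum rate in $\RI^{(rk)}(L,L)\subseteq\mathcal{C}(L,L)$ thus exceeds it by at least $\kappa_k$.\hfill$\blacksquare$

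\section{Summary and Concluding Remarks}\label{SEC:summary}

Holding part of the auxiliary pair fixed over several channel uses gives an inner bound that contains the one in \cite{GKP}. In the worst case the gain is a factor of $4/3$ without leakage constraints, and a factor of $2$ as soon as one threshold is finite. No coding scheme can gain more. The same factors are lost by every fixed-length extension of the Marton-type bound, and for equal thresholds one channel makes all such extensions suboptimal.

We have not characterized the leakage-capacity region of a general BC. We do not know whether $\RN=\mathcal{C}$, and we give no bounds on $r$ or on the auxiliary alphabets in Theorem~\ref{TM:inner}. The extremal channels have large alphabets, and their graph is obtained by a probabilistic argument. Theorem~\ref{TM:nofinite} is proved only for $L_1=L_2$.

\appendices

\section{Proof of Lemma \ref{LEM:graph}}\label{APP:graph}

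Select each unordered pair $\{a,a'\}$, including those with $a=a'$, independently with probability $2^{-m}$. Let $G$ consist of both orderings of the selected pairs.

Each degree is binomial with mean $2^{d-m}\geq2^{d/2}$. By the Chernoff bound, part 1 fails with probability at most $2^{d+1}\exp(-2^{d/2}/12)$. This is less than $1/2$ for $d\geq16$.

For part 2, fix nonempty $B_1,B_2$ whose smaller size is at most $2^m$ and whose larger size is $b$. Let $Z$ count the selected unordered pairs that have an ordering in $B_1\times B_2$. Then $|G\cap(B_1\times B_2)|\leq2Z$, and $Z$ is binomial with mean at most $b$. Hence
\[
\Prob(Z\geq3db)\leq\Big(\frac{e}{3d}\Big)^{3db}\leq2^{-3db}.
\]
There are at most $2^{2db}$ such pairs of sets. So part 2 fails with probability at most $\sum_{b\geq1}2^{-db}<1/2$, and some $G$ has both properties.\hfill$\blacksquare$

\section{Proof of Lemma \ref{LEM:hash}}\label{APP:hash}

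The matrix $\Gamma_j$ is independent of $(U_1,U_2,X)$, and $\Prob(\Gamma_ja=\Gamma_ja')=2^{-h_j}$ for $a\neq a'$.

For the first claim, let $N$ be the number of $a\in\mathcal{L}_j(U_j)$ with $\Gamma_ja=\Gamma_jA_j$. It is a function of $(U_j,Y_j)$, and on $E$ the vertex $A_j$ is one of these $N$ candidates. Since $\Ex[N|E]\leq1+2^{h_j}2^{-h_j}=2$,
\[
H(A_j|U_j,Y_j,E)\leq\Ex[\log N|E]\leq1 .
\]

For the second claim, let $q_u=\Prob(E|U_j=u)$ and consider $u$ with $q_u>0$. Given $U_j=u$ and $E$, every value of $A_j$ has probability at most $2^{-h_j}/q_u$. The collision probability of $\Gamma_jA_j$, averaged over $\Gamma_j$, is therefore at most $2^{-h_j}(1+1/q_u)$. Entropy is at least minus the logarithm of the collision probability, so Jensen's inequality gives
\[
H(\Gamma_jA_j|\Gamma_j,U_j=u,E)\geq h_j-\log(1+1/q_u).
\]
Since $H(\Gamma_jA_j|\Gamma_j,E)\leq h_j$,
\[
\Prob(E)\,I(U_j;Y_j|E)\leq\sum_{u:\,q_u>0}\Prob(U_j=u)\,q_u\log(1+1/q_u)\leq1,
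\]
where the last step uses $q\log(1+1/q)\leq1$ for $0<q\leq1$.\hfill$\blacksquare$

\section{Proof of Lemma \ref{LEM:split}}\label{APP:split}

Let $B_j=\{a:\Prob(A_j=a)\geq2^{-m}\}$, so that $|B_j|\leq2^m$. Put $G_0=G\cap(B_1^c\times B_2^c)$. The rest of $G$ lies in the two disjoint boxes $B_1\times\mathbb{F}_2^d$ and $B_1^c\times B_2$.

Every sub-box of either box has a side of size at most $2^m$. By Lemma~\ref{LEM:graph}, the larger side of a nonempty sub-box contains a vertex that meets at most $D$ pairs of $G$ in that sub-box. If this vertex is on side $j$, assign those pairs to $G_j$, delete the vertex from side $j$, and repeat. Doing so for both boxes assigns at most $2D$ pairs to each vertex on each side. This proves part 1.

For part 2, let $f_j(a)=\Prob(\{A_j=a\}\cap E)$. Then $0\leq f_j\leq2^{-m}$ and $\sum_af_j(a)\leq1$. The extreme points of the set of such functions are $2^{-m}$ times indicators of sets of size at most $2^m$. By bilinearity and Lemma~\ref{LEM:graph},
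\[
\sum_{(a_1,a_2)\in G}f_1(a_1)f_2(a_2)\leq2^{-2m}\cdot D2^m=D2^{-m}.
\]
Given $E$, the joint law of $(A_1,A_2)$ gives $G$ probability one. The product of its marginals gives $G$ probability at most $D2^{-m}/\Prob(E)^2$. Data processing for relative entropy now yields $I(A_1;A_2|E)\geq m-\log D+2\log\Prob(E)$.\hfill$\blacksquare$

\end{document}
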